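\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}

\title{A finitely homogeneous structure without the small index property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a countable structure that is homogeneous in a finite relational language and does not have the small index property. We also find two such structures whose automorphism groups are isomorphic as abstract groups but not as topological groups.
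\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a countable $\omega$-categorical structure is how much of it can be recovered from its automorphism group. With the topology of pointwise convergence, the group determines the structure up to bi-interpretability (\cite{AZ86}). So the problem is whether the abstract group determines its own topology. The most common way to prove that it does is through the following property:

\begin{definition}
A countable structure $M$ has the \emph{small index property} if every subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ is open.
\end{definition}

This property holds for the pure set (\cite{DNT86}), the rational order (\cite{Tru89}), the random graph and all $\omega$-stable $\omega$-categorical structures (\cite{HHLS93}), the Henson graphs (\cite{Her98}), and the limits of free amalgamation classes in finite relational languages (\cite{SS20}). See \cite{KR07} for the general method of ample generics, and \cite{Rub94} for a different approach to reconstruction.

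It does not hold for all $\omega$-categorical structures. An example of Cherlin and Hrushovski (see \cite{Las91}) has, for each $n$, a generic equivalence relation with two classes on $n$-tuples. Its automorphism group maps onto $(\Z/2\Z)^{\omega}$, and so has subgroups of index $2$ that are not open. Building on this example, Evans and Hewitt (\cite{EH90}) found two $\omega$-categorical structures whose automorphism groups are isomorphic, but not topologically isomorphic. Both constructions use independent relations of unbounded arity. These relations can be encoded in a finite language (\cite{BEKP18}), but the encoded structures are not homogeneous in that language. This leaves out the following class:

\begin{definition}
A countable structure is \emph{finitely homogeneous} if its language is finite and relational, and every isomorphism between its finite substructures extends to an automorphism.
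\end{definition}

The following is a long-standing problem about this class; see Macpherson's survey \cite{Mac11}.

\begin{question}\label{mainquestion}
Does every finitely homogeneous structure have the small index property?
\end{question}

We answer it in the negative:

\begin{theorem}\label{main}
There is a finitely homogeneous structure $M$ with a continuous surjective homomorphism $\Aut(M) \to (\Z/2\Z)^{\omega}$. In particular, $\Aut(M)$ has a subgroup of index $2$ that is not open, and $M$ does not have the small index property.
\end{theorem}

Reconstruction itself also fails, even when both structures are required to be finitely homogeneous:

\begin{theorem}\label{reconstruction}
There are finitely homogeneous structures $M_1$ and $M_2$ such that $\Aut(M_1)$ and $\Aut(M_2)$ are isomorphic as groups, but not as topological groups. In particular, $M_1$ and $M_2$ are not bi-interpretable.
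\end{theorem}

On the way to Theorem \ref{reconstruction}, we show that every second countable nilpotent profinite group of finite exponent is the Galois group of a finitely homogeneous structure (Theorem \ref{galois}). Cameron (\cite{Cam26}, Question 3.1) asks what distinguishes the finitely homogeneous structures among the $\omega$-categorical ones. By our results, neither the small index property nor finiteness of the Galois group is a necessary condition.

Our construction shares an idea with Mutchnik's $\mathrm{NSOP}_1$ theory without the existence axiom (\cite{Mut24}). There, generic parameters color a forest under a local rule: one of finitely many alternatives must hold at each vertex, while each alternative can hold only boundedly often in a star of the corresponding kind. The rule has many solutions but no invariant one, and each solution defines functions that select neighbors and can be iterated. We use a rule of the same shape as the three-color rule in Section 3 of \cite{Mut24}. A leaf of a tree selects the nearest point on each path. It selects only one point of each path, but the center of a tripod must be selected on one of the three sides. Counted with signs, this disjunction becomes an equation (Claim \ref{tripod}), and iterating the selection gives infinitely many independent equations on a single set (Lemma \ref{equations}). We then add colorings to the structure as generic parameters. Our parameters give only partial colorings, which is what makes the result finitely homogeneous (Lemma \ref{covering}).

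Some ingredients are borrowed. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il (\cite{EHN19}) iterate a non-invariant orientation of a sparse graph to distinguish infinitely many kinds of pairs in an $\omega$-categorical structure. The relations we use on the leaves of a tree are classical (\cite{Cam87}, \cite{AN98}), and trees whose nodes carry further trees appear in \cite{BM06}. Passing from invariant systems of linear equations to finite covers is standard (\cite{EMI97}). The deduction of Theorem \ref{reconstruction} from Theorem \ref{galois} follows the strategy of \cite{EH90}.

\section{The construction}

All permutation groups act on countable sets and carry the topology of pointwise convergence. We use freely that a continuous surjective homomorphism of Polish groups is open.

For $k \geq 2$, call $H \leq \Sym(\Omega)$ \emph{$k$-ary} if it has finitely many orbits on $\Omega^k$, and any two tuples $\bar a, \bar b \in \Omega^n$ lie in the same orbit whenever $(a_{i_1}, \ldots, a_{i_k})$ and $(b_{i_1}, \ldots, b_{i_k})$ do for all $i_1, \ldots, i_k \leq n$. Say that $H$ has \emph{finite arity} if it is $k$-ary for some $k$. A closed group has finite arity if and only if it is the automorphism group of a finitely homogeneous structure on $\Omega$: take the orbits on $\Omega^k$ as the relations. Finite arity passes to the closure of $H$, to the action on an invariant subset of $\Omega^n$, and to the action on $\Omega \times J$ where $J$ is a finite set on which $H$ acts trivially.

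Let $S$ be a finite set with $|S| \geq 2$. A \emph{plane tree on $S$} is a finite tree whose vertices of degree $1$ are the elements of $S$ and whose other vertices, the \emph{branch vertices}, have degree $3$, together with a cyclic order on the three edges at each branch vertex. If $|S| \leq 1$, a plane tree on $S$ consists of no data. For distinct $\alpha, \beta, \gamma \in S$, let $m(\alpha, \beta, \gamma)$ be the branch vertex separating them. Let $\varepsilon(\alpha, \beta, \gamma) = 1$ if the edges from this vertex towards $\alpha, \beta, \gamma$ are in cyclic order, and let $\varepsilon(\alpha, \beta, \gamma) = -1$ otherwise. A plane tree is determined by $\varepsilon$ and the quaternary relation on $S$ saying that the path from $\alpha$ to $\beta$ is disjoint from the path from $\gamma$ to $\delta$. Restricting these relations to a subset of $S$ amounts to taking the subtree it spans and suppressing the vertices of degree $2$.

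A \emph{grove} consists of a nonempty finite set of \emph{nodes} and a finite set of \emph{ports}, with the following data:

\smallskip
(G1) The nodes form a rooted tree, ordered by $\leq$ with the root least. We write $b \wedge c$ for the meet of $b$ and $c$.

(G2) Each port $\alpha$ has an \emph{owner} $o(\alpha)$, which is a node. For each node $b$, there is a plane tree $T_b$ on the set of ports owned by $b$.

(G3) Each branch vertex of $T_b$ is labeled by a node strictly below $b$. We write $\lambda(\alpha, \beta, \gamma)$ for the label of $m(\alpha, \beta, \gamma)$.

(G4) For nodes $b < c$, there is an ordered pair $e(b,c) = (e_1(b,c), e_2(b,c))$ of distinct ports owned by $b$, and $e(b,c) = e(b,c')$ whenever $b < c \leq c'$.
\smallskip

We view groves as structures in a finite language. It has a predicate for the nodes, the order $\leq$, the ternary and quaternary relations describing the trees $T_b$, and the functions $\wedge, o, \lambda, e_1, e_2$. Where a function has not been defined above, it returns its first argument. A nonempty substructure of a grove is a grove.

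\begin{lemma}\label{amalgamation}
The class of groves has the amalgamation and joint embedding properties.
\end{lemma}

\begin{proof}
Call an extension of a grove $A$ \emph{basic} if it is of one of the following kinds:

\smallskip
(E1) Insert a new node $b$ immediately below a node $c$, so that $c$ is its only child. Give $b$ two new ports, which form $e(b,c)$. For old nodes $a < c$, put $e(a,b) = e(a,c)$.

(E2) Give a node $b$ one new port. If $b$ already owns at least two ports, attach the new one to a new branch vertex subdividing an edge of $T_b$. Give this vertex a cyclic order, and a label in $A$ strictly below $b$.

(E3) Give a node $b$ a new child $c$, which has no ports or children, and let $e(b,c)$ be a pair of distinct ports already owned by $b$.
\smallskip

We first show that if $A$ is a proper substructure of a grove $B$, then some substructure of $B$ is a basic extension of $A$. Suppose that some node $b \in B \setminus A$ lies below a node of $A$. Let $c \in A$ be the meet of the nodes of $A$ above $b$, so $b < c$. If $a \in A$ is a node incomparable with $b$, then $a \wedge b = a \wedge c$. With (G4), this shows that $A \cup \{b, e_1(b,c), e_2(b,c)\}$ is a substructure, and it is of kind (E1).

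So we may assume that the nodes of $A$ are downward closed in $B$. If some port $\alpha \in B \setminus A$ has its owner in $A$, then $A \cup \{\alpha\}$ is a substructure by (G3), of kind (E2). Otherwise $B \setminus A$ contains a node. If $c$ is a minimal such node, then $A \cup \{c\}$ is a substructure of kind (E3).

Next we show that two basic extensions of $A$ are either isomorphic over $A$, or have an amalgam over $A$ that is a basic extension of both. Two extensions of kind (E1) at the same $c$ are isomorphic over $A$. So are two extensions of kind (E2) at the same node, if that node owns at most one port. If two extensions of kind (E2) subdivide the same edge, subdivide it twice, in either order, and let each new branch vertex keep its label and cyclic order. In all remaining cases the two operations do not interfere, and we perform both. Note that (G4) allows different children of $b$ to have the same pair of ports.

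Every extension of groves is thus a chain of basic extensions, and two such chains can be amalgamated one square at a time. Joint embedding follows, because every grove has a substructure consisting of a single node.
\end{proof}

Let $\B$ be the Fra\"iss\'e limit of the class of groves. The next lemma is the reason for taking labels below the owner: such a label creates no new meets.

\begin{lemma}\label{arity}
The group $\Aut(\B)$ has finite arity.
\end{lemma}

\begin{proof}
Let $Z \subseteq \B$ be finite and nonempty. Let $V_0$ consist of the nodes in $Z$ and the owners of the ports in $Z$, and let $S_0$ be the set of ports in $Z$. Put
\begin{align*}
V_1 &= \{c \wedge c' : c, c' \in V_0\},\\
S_1 &= S_0 \cup \{e_i(b,c) : b \in V_1,\ c \in V_0,\ b < c,\ i = 1,2\},\\
V_2 &= V_1 \cup \{\lambda(\alpha,\beta,\gamma) : \alpha, \beta, \gamma \in S_1 \text{ distinct, with the same owner}\},\\
S_2 &= S_0 \cup \{e_i(b,c) : b \in V_2,\ c \in V_0,\ b < c,\ i = 1,2\}.
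\end{align*}
We claim that $V_2 \cup S_2$ is the substructure $\langle Z \rangle$ generated by $Z$. It is closed under $o$. Every node of $V_2$ is less than or equal to a node of $V_0$. So the meet of two incomparable nodes of $V_2$ lies in $V_1$, and by (G4) the set is closed under $e_1$ and $e_2$.

It remains to consider $\lambda$. The ports of $S_2$ with owner in $V_1$ lie in $S_1$, so the values of $\lambda$ on them lie in $V_2$. Let $b \in V_2 \setminus V_1$. Then $b$ owns no port of $S_0$. If $c, c' \in V_0$ are above $b$, then $b < c \wedge c'$, because $c \wedge c' \in V_1$, and so $e(b,c) = e(b,c')$. Thus $b$ owns only two ports of $S_2$, and they give no value of $\lambda$. This proves the claim.

The elements of $V_1, S_1, V_2, S_2$ are values of terms in at most $2, 3, 9, 10$ elements of $Z$, respectively. Also $|\langle Z \rangle|$ is bounded in terms of $|Z|$, so $\Aut(\B)$ has finitely many orbits on each $\B^n$. Suppose that all corresponding $40$-element subtuples of $\bar a$ and $\bar b$, with repetitions allowed, lie in the same orbit. Consider the assignment $t(\bar a) \mapsto t(\bar b)$, for terms $t$ with at most $10$ variables. It is a well-defined bijection $\langle \bar a \rangle \to \langle \bar b \rangle$. It is an isomorphism, because the relations and the graphs of the functions have arity at most $4$. By homogeneity it extends to an automorphism.
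\end{proof}

An \emph{arc} is an ordered pair of distinct ports of $\B$ with the same owner, which we call the owner of the arc. Let $X$ be the set of arcs, and let $\Z[X]$ be the free abelian group on $X$. For distinct ports $\alpha, \beta, \gamma$ with owner $b$, put
\[
\out(\alpha, \beta, \gamma) = e(\lambda(\alpha, \beta, \gamma), b) \in X.
\]
The owner of this arc is strictly below $b$. In any finite subgrove containing the three ports, the arc depends only on the branch vertex $m(\alpha, \beta, \gamma)$.

A \emph{triangle} is such a triple $\tau = (\alpha, \beta, \gamma)$ with $\varepsilon(\tau) = 1$. Its \emph{sides} are the arcs $(\alpha, \beta)$, $(\beta, \gamma)$, $(\gamma, \alpha)$, and $\partial \tau \in \Z[X]$ is their sum. Every arc $r$ is $\out(\tau)$ for some triangle $\tau$. Indeed, let $b$ be the owner of $r$, and extend the grove generated by $r$ by a child $c$ of $b$ with $e(b,c) = r$. Give $c$ three ports, whose branch vertex has label $b$. This extension embeds in $\B$ over $r$.

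We now make a choice that is not invariant. For each node $b$ of $\B$, fix a port $\xi_b$ owned by $b$. Define an additive map $f : \Z[X] \to \Z[X]$ on an arc $(\alpha, \beta)$ with owner $b$ by
\[
f(\alpha, \beta) =
\begin{cases}
\varepsilon(\alpha, \beta, \xi_b)\, \out(\alpha, \beta, \xi_b) & \text{if } \xi_b \notin \{\alpha, \beta\},\\
0 & \text{otherwise.}
\end{cases}
\]
So $\xi_b$ selects the nearest vertex on the path from $\alpha$ to $\beta$, and $f$ follows the label of that vertex. The sum of these selections around a triangle does not depend on $\xi_b$:

\begin{claim}\label{tripod}
For every triangle $\tau$, we have $f(\partial \tau) = \out(\tau)$.
\end{claim}

\begin{proof}
Let $\tau = (\alpha, \beta, \gamma)$ have owner $b$, and write $\xi = \xi_b$. Rotating $\tau$ cyclically changes neither side of the equation. So if $\xi$ is one of the three ports, we may assume $\xi = \alpha$. Then $f(\alpha, \beta) = f(\gamma, \alpha) = 0$ and $f(\beta, \gamma) = \out(\tau)$.

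Otherwise, the plane tree on $\{\alpha, \beta, \gamma, \xi\}$ has two branch vertices. We may assume that one is adjacent to $\alpha$ and $\xi$, and the other to $\beta$ and $\gamma$. At the first vertex, we have $m(\alpha, \beta, \xi) = m(\gamma, \alpha, \xi)$ and
\[
\varepsilon(\alpha, \beta, \xi) = \varepsilon(\alpha, \gamma, \xi) = -\varepsilon(\gamma, \alpha, \xi).
\]
So $f(\alpha, \beta) + f(\gamma, \alpha) = 0$. At the second vertex, we have $m(\beta, \gamma, \xi) = m(\tau)$ and $\varepsilon(\beta, \gamma, \xi) = \varepsilon(\beta, \gamma, \alpha) = 1$. So $f(\beta, \gamma) = \out(\tau)$.
\end{proof}

Iterating $f$ gives the only property of $\B$ that we will use later. Here and below, a function on a set $Y$ with values in an abelian group is extended additively to $\Z[Y]$.

\begin{lemma}\label{equations}
There are a countable set $Y$, a closed group $H \leq \Sym(Y)$ of finite arity, nonempty $H$-invariant sets $W_n \subseteq \Z[Y]$ for $n < \omega$, and functions $\varphi_j : Y \to \{-1, 0, 1\}$ for $j < \omega$ with pairwise disjoint supports, such that for all $w \in W_n$,
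\[
\varphi_j(w) = \begin{cases} 1 & \text{if } j = n,\\ 0 & \text{if } j \neq n. \end{cases}
\]
\end{lemma}

\begin{proof}
Let $Y = X \times X$, and let $H$ be the closure of the group induced on $Y$ by $\Aut(\B)$. It has finite arity by Lemma \ref{arity}.

For an arc $r$, define sets $\mathcal{C}_n(r) \subseteq \Z[X]$ by induction. Let $\mathcal{C}_0(r) = \{r\}$. Let $\mathcal{C}_{n+1}(r)$ consist of all sums $v_1 + v_2 + v_3$, where $v_i \in \mathcal{C}_n(u_i)$ and $u_1, u_2, u_3$ are the sides of a triangle $\tau$ with $\out(\tau) = r$. These sets are nonempty, because such a triangle always exists. Identifying $\Z[Y]$ with $\Z[X] \otimes \Z[X]$, put
\[
W_n = \{v \otimes r : r \in X,\ v \in \mathcal{C}_n(r)\}.
\]
This definition does not involve the ports $\xi_b$. So $W_n$ is invariant under $\Aut(\B)$, and hence under $H$, since its elements have finite support.

Let $\varphi_j(u, r)$ be the coefficient of $r$ in $f^j(u)$. For an arc $u$, each $f^j(u)$ is $0$ or plus or minus an arc, and the owners of these arcs strictly decrease with $j$. So the $\varphi_j$ take values in $\{-1,0,1\}$ and have disjoint supports.

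We claim that if $v \in \mathcal{C}_n(r)$, then $f^n(v) = r$, and for $j < n$ every arc occurring in $f^j(v)$ has owner strictly above that of $r$. This is trivial for $n = 0$. Let $v = v_1 + v_2 + v_3 \in \mathcal{C}_{n+1}(r)$, with $\tau$ as above. For $j \leq n$, by induction, the owners of the arcs in $f^j(v)$ are greater than or equal to the owner of $\tau$, which is strictly above the owner of $r$. Moreover $f^n(v) = \partial \tau$, so $f^{n+1}(v) = r$ by Claim \ref{tripod}. This proves the claim.

Finally, if $v \in \mathcal{C}_n(r)$ and $j > n$, then $f^j(v) = f^{j-n}(r)$ involves only arcs with owner strictly below that of $r$. Since $\varphi_j(v \otimes r)$ is the coefficient of $r$ in $f^j(v)$, the lemma follows.
\end{proof}

Let $K$ be the group of functions $\kappa : Y \to \F_2$ that are constant on each $W_n$. It is a closed $H$-invariant subgroup of the compact group $\F_2^Y$. Let $\chi(\kappa) \in \F_2^{\omega}$ be the sequence of these constant values. The homomorphism $\chi$ is $H$-invariant. It is also surjective: for $c \in \F_2^{\omega}$, the sum $\sum_j c_j \varphi_j$ has at most one nonzero term at each point of $Y$, and takes the value $c_n$ on $W_n$.

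Let $G = K \rtimes H$ act on $N = Y \times \F_2$ by
\[
(\kappa, h) \cdot (y, i) = (hy,\ i + \kappa(hy)).
\]
This action is faithful, and $G$ is closed in $\Sym(N)$, being the product of a compact subgroup and a closed subgroup. Extend $\chi$ to a surjective homomorphism $G \to \F_2^{\omega}$ by $\chi(\kappa, h) = \chi(\kappa)$. It is continuous: for fixed $w \in W_n$, its $n$th coordinate is $\kappa(hw)$, which is determined by the images of the points $(y, 0)$ with $y$ in the support of $w$.

So $G$ has the quotient we want, and contains the group $H$ of finite arity. This does not make $G$ itself of finite arity. The next lemma repairs this. Every pair of points will be a parameter for a partial coloring of $k$-tuples, and every finite set will contain a pair that colors all of its $k$-tuples.

\begin{lemma}\label{covering}
Let $G \leq \Sym(N)$ be a closed group with a subgroup $H$ of finite arity. Then there are a finitely homogeneous structure $M$, a surjection $\pi : M \to N$, and a continuous surjective homomorphism $\pi_* : \Aut(M) \to G$ such that $\pi \circ \sigma = \pi_*(\sigma) \circ \pi$ for all $\sigma \in \Aut(M)$. Moreover, every open normal subgroup of $\Aut(M)$ contains $\ker \pi_*$.
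\end{lemma}

\begin{proof}
Let $H$ be $k$-ary, with $k \geq 2$, and let $Q$ be the finite set of $H$-orbits on $N^k$. Let $\mathcal{L}$ have a $(k+2)$-ary relation symbol $\rho_q(a, b; \bar x)$ for each $q \in Q$. Let $Z$ be a finite subset of an $\mathcal{L}$-structure, let $a, b \in Z$ be not necessarily distinct, and let $p : Z \to N$. Say that $(a,b)$ \emph{displays $p$ on $Z$} if, for all $\bar x \in Z^k$ and $q \in Q$,
\[
\rho_q(a, b; \bar x) \iff p(\bar x) \in q.
\]
This depends only on the structure induced on $Z$. Since $H$ is $k$-ary, two maps displayed on $Z$ by the same pair differ by an element of $H$.

Let $\mathcal{K}$ be the class of pairs $(A, \pi)$, where $A$ is a finite $\mathcal{L}$-structure, $\pi : A \to N$ is any map, and for all nonempty $Z \subseteq A$:

\smallskip
(P1) Some pair from $Z$ displays some map on $Z$.

(P2) If a pair from $Z$ displays $p$ on $Z$, then $p = g \circ \pi|_Z$ for some $g \in G$.
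\smallskip

The class $\mathcal{K}$ is closed under substructures, and under replacing $\pi$ by $g \circ \pi$ for $g \in G$. Taking $Z = A$ in (P1) and (P2), we get:

\smallskip
($*$) If $(A, \pi)$ and $(A, \pi')$ are in $\mathcal{K}$, then $\pi' = g \circ \pi$ for some $g \in G$.
\smallskip

We show that $\mathcal{K}$ has amalgamation, for embeddings that commute with the maps to $N$. Let $(A_1, \pi_1)$ and $(A_2, \pi_2)$ agree on $A_0 = A_1 \cap A_2$, which may be empty. Let $C = A_1 \cup A_2$ and $\pi = \pi_1 \cup \pi_2$. Call a pair $(a,b)$ \emph{new} if $a \in A_1 \setminus A_0$ and $b \in A_2 \setminus A_0$. Keep the relations of $A_1$ and $A_2$. For each new pair $(a,b)$ and each $\bar x \in C^k$, add $\rho_q(a, b; \bar x)$, where $q$ is the orbit of $\pi(\bar x)$. Add nothing else.

Then $A_1$ and $A_2$ are substructures of $C$, so (P1) and (P2) hold for their subsets. Suppose $Z$ meets both $A_1 \setminus A_0$ and $A_2 \setminus A_0$. Then $Z$ contains a new pair, and every new pair from $Z$ displays $\pi|_Z$. No other pair $(a,b)$ displays anything on $Z$: as $k \geq 2$, some $\bar x \in Z^k$ meets both differences, and no $\rho_q(a, b; \bar x)$ holds. So $(C, \pi) \in \mathcal{K}$.

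Regard the fibers of $\pi$ as countably many unary predicates. Then $\mathcal{K}$ is a Fra\"iss\'e class. Let $(M, \pi)$ be its limit, where $M$ denotes the $\mathcal{L}$-structure alone. The map $\pi$ is onto, because $\mathcal{K}$ has a one-point structure over each point of $N$. For $g \in G$, the pair $(M, g \circ \pi)$ is also a Fra\"iss\'e limit of $\mathcal{K}$. So back-and-forth gives:

\smallskip
($**$) Let $\iota : A \to A'$ be an isomorphism of finite substructures of $M$, and let $g \in G$ satisfy $\pi \circ \iota = g \circ \pi|_A$. Then $\iota$ extends to some $\sigma \in \Aut(M)$ with $\pi \circ \sigma = g \circ \pi$.
\smallskip

By ($*$), such a $g$ exists for every $\iota$. So $M$ is finitely homogeneous.

Let $\sigma \in \Aut(M)$. By ($*$), on each finite subset of $M$ the map $\pi \circ \sigma$ agrees with $g \circ \pi$ for some $g \in G$. Hence $\sigma$ induces a permutation $\pi_*(\sigma)$ of $N$, which lies in $G$ because $G$ is closed. The map $\pi_*$ is a continuous homomorphism, and it is onto by ($**$) with $A = \emptyset$.

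Finally, let $O$ be an open normal subgroup of $\Aut(M)$, and let $\sigma \in \ker \pi_*$. Choose a finite $A \subseteq M$ whose pointwise stabilizer lies in $O$. Amalgamate $A \cup \sigma(A)$ with a disjoint copy $A'$ of $(A, \pi|_A)$ over the empty set, as above, and embed the result in $(M, \pi)$ over $A \cup \sigma(A)$. Whether a relation holds of a tuple meeting both parts depends only on the part and the $\pi$-image of each entry. Since $\pi \circ \sigma = \pi$, the map $\sigma|_A \cup \mathrm{id}_{A'}$ is therefore a partial isomorphism. Extend it to $\sigma' \in \Aut(M)$. The pointwise stabilizer of $A'$ is conjugate to that of $A$, so $\sigma' \in O$. Also $(\sigma')^{-1}\sigma$ fixes $A$ pointwise, so it lies in $O$. Hence $\sigma \in O$.
\end{proof}

Apply Lemma \ref{covering} to $G = K \rtimes H$. The composite $\chi \circ \pi_* : \Aut(M) \to \F_2^{\omega}$ is continuous and surjective. The vector space $\F_2^{\omega}$ has dimension $2^{\aleph_0}$, so it has $2^{2^{\aleph_0}}$ subgroups of index $2$. Their preimages are distinct subgroups of index $2$ in $\Aut(M)$. But $\Aut(M)$ is second countable, so it has at most $2^{\aleph_0}$ open subsets. Theorem \ref{main} follows, and with it the negative answer to Question \ref{mainquestion}.

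\begin{remark}
Pulling back the closed subgroups of $\F_2^{\omega}$ shows that $\Aut(M)$ has $2^{\aleph_0}$ closed normal subgroups, and infinitely many open subgroups of index $2$. In particular, it has no smallest open subgroup of finite index. So finitely homogeneous structures need not be $G$-finite in the sense of Lascar (see \cite{Las91}).
\end{remark}

\section{Galois groups and reconstruction}

For a topological group $G$, let $G^{\circ}$ be the intersection of its open subgroups of finite index. For countable $\omega$-categorical $M$, the \emph{Galois group} of $M$ is the profinite group $\Aut(M)/\Aut(M)^{\circ}$. It is the group induced by $\Aut(M)$ on $\mathrm{acl}^{eq}(\emptyset)$. In the previous section we used linear equations to give it an infinite abelian quotient. Multilinear equations give the following:

\begin{theorem}\label{galois}
Let $\Lambda$ be a second countable nilpotent profinite group of finite exponent. Then there are a finitely homogeneous structure $M$ and a continuous surjective homomorphism $\psi : \Aut(M) \to \Lambda$ with kernel $\Aut(M)^{\circ}$.

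Given a finite continuous quotient $\bar\Lambda$ of $\Lambda$, we may also arrange that there is an equivariant map $\nu : M \to \bar\Lambda$, where $\Aut(M)$ acts on $\bar\Lambda$ by left multiplication through $\psi$.
\end{theorem}

Fix $d \geq 1$ and a finite commutative ring $R$. For a set $I$, let $U(I)$ be the set of functions $a$ from the words of length at most $d$ over $I$ to $R$ that take the value $1$ on the empty word. Multiply them by
\begin{equation}\label{product}
(ab)(y_1, \ldots, y_j) = \sum_{i=0}^{j} a(y_1, \ldots, y_i)\, b(y_{i+1}, \ldots, y_j).
\end{equation}
This is the profinite group of power series with constant term $1$ in noncommuting variables $t_y$, $y \in I$, truncated above degree $d$. We use the following theorem of Zassenhaus (\cite{Zas39}).

\begin{fact}\label{zassenhaus}
Let $R = \F_p$, and let $\Phi$ be the free group on $x_0, \ldots, x_{n-1}$, with lower central series $\Phi = \Phi_1 \geq \Phi_2 \geq \cdots$. The kernel of the homomorphism $\Phi \to U(\{0, \ldots, n-1\})$ given by $x_i \mapsto 1 + t_i$ is generated by the elements $x^{p^j}$ with $x \in \Phi_i$ and $ip^j > d$.
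\end{fact}

\begin{claim}\label{subquotient}
For suitable $d$ and $R$, the group $\Lambda$ is a continuous quotient of a closed subgroup $\Delta$ of $U(\omega)$.
\end{claim}

\begin{proof}
Let $\Lambda$ have exponent $\ell$ and class at most $c$, where $c \geq 1$. Take $d = c\ell$ and $R = \prod_{p \mid \ell} \F_p$; we may assume $\ell > 1$. Both $\Lambda$ and $U(\omega)$ split as products over the primes dividing $\ell$. So it suffices to treat one Sylow subgroup, and we assume that $\Lambda$ is pro-$p$ and $R = \F_p$.

Choose topological generators $g_n$, $n < \omega$, of $\Lambda$ that converge to $1$. For example, list coset representatives for the successive terms of a descending base of open normal subgroups. Let $\Delta'$ be the closed subgroup of $U(\omega) \times \Lambda$ generated by the pairs $(1 + t_n, g_n)$. It projects onto $\Lambda$. By compactness, it is enough to show that it projects injectively to $U(\omega)$.

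Let $L$ be a finite continuous quotient of $\Lambda$, and choose $n$ so that $g_i$ is trivial in $L$ for all $i \geq n$. The image of $\Delta'$ in $U(\{0, \ldots, n-1\}) \times L$ is generated by the images of the first $n$ pairs. If $ip^j > d$, then $i > c$ or $p^j > \ell$. So by Fact \ref{zassenhaus}, this image is the graph of a homomorphism. Thus if $(1, g) \in \Delta'$, then $g$ is trivial in every such $L$, and $g = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
Take $d, R, \Delta$ from Claim \ref{subquotient}, and $Y, H, W_n, \varphi_j$ from Lemma \ref{equations}. We first find a group with quotient $\Lambda$, and then remove its other finite quotients.

Extend each $a \in U(Y)$ multilinearly to tuples from $\Z[Y]$. Formula \eqref{product} still holds for such tuples. Let $K$ be the set of $a \in U(Y)$ such that, for all $j \leq d$ and $n_1, \ldots, n_j < \omega$, the value $a(w_1, \ldots, w_j)$ is the same for all choices of $w_i \in W_{n_i}$. Call this value $\chi(a)(n_1, \ldots, n_j)$. By \eqref{product}, $K$ is a closed submonoid of a profinite group, hence a subgroup, and $\chi : K \to U(\omega)$ is a continuous homomorphism. Both $K$ and $\chi$ are invariant under $H$. The map $\chi$ is onto. Indeed, for $c \in U(\omega)$, the formula
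\[
a(y_1, \ldots, y_j) = \sum_{n_1, \ldots, n_j} c(n_1, \ldots, n_j)\, \varphi_{n_1}(y_1) \cdots \varphi_{n_j}(y_j)
\]
has at most one nonzero term, and defines an element of $K$ with $\chi(a) = c$.

Let $J$ be the finite group of upper unitriangular matrices over $R$ with rows and columns indexed by $0, \ldots, d$. For $a \in U(Y)$ and $\bar y \in Y^d$, let $a[\bar y] \in J$ have $(i,j)$ entry $a(y_{i+1}, \ldots, y_j)$ for $i \leq j$. By \eqref{product}, $(ab)[\bar y] = a[\bar y]\, b[\bar y]$. So $G_0 = \chi^{-1}(\Delta) \rtimes H$ acts faithfully on $N_0 = Y^d \times J$ by
\[
(a, h) \cdot (\bar y, s) = (h \bar y,\ a[h \bar y]\, s).
\]
As in Section 2, $G_0$ is closed in $\Sym(N_0)$, the subgroup $H$ has finite arity on $N_0$, and $(a,h) \mapsto \chi(a)$ is continuous. Composing with $\Delta \to \Lambda$, we get a continuous surjective homomorphism $\chi_0 : G_0 \to \Lambda$ whose kernel contains $H$.

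Now let $G$ be the group of permutations of $\omega \times N_0$ of the form
\[
(i, z) \mapsto (s(i), g_i z),
\]
where $s \in \Sym(\omega)$, $g_i \in G_0$, and $\chi_0(g_i)$ does not depend on $i$. This group is closed, and the common value of the $\chi_0(g_i)$ defines a continuous surjective homomorphism $\chi_1 : G \to \Lambda$. The kernel of $\chi_1$ contains the full wreath product of $H$ by $\Sym(\omega)$. This wreath product has finite arity, since the orbits of pairs determine which entries of a tuple lie in a common block $\{i\} \times N_0$.

We claim that $G^{\circ} = \ker \chi_1$. As $\Lambda$ is profinite, $G^{\circ} \leq \ker \chi_1$. Conversely, let $O$ be an open normal subgroup of $G$. For some finite $I \subseteq \omega$, it contains the pointwise stabilizer of the blocks indexed by $I$. By normality, it contains the pointwise stabilizer of any $|I|$ blocks. Given $g \in \ker \chi_1$, there is $g' \in \ker \chi_1$ that agrees with $g$ on the blocks indexed by $I$ and fixes all but finitely many blocks pointwise. Then $g'$ and $(g')^{-1}g$ lie in $O$, so $g \in O$. Every open subgroup of finite index contains an open normal subgroup, so the claim follows.

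Let $G$ act on $N = \omega \times N_0 \times \bar\Lambda$, using $\chi_1$ and left multiplication in the last coordinate. It is still closed, with the same topology, and still has a subgroup of finite arity. Apply Lemma \ref{covering}. Let $\psi = \chi_1 \circ \pi_*$, and let $\nu$ be the last coordinate of $\pi$. Every open subgroup of finite index in $\Aut(M)$ contains $\ker \pi_*$, and $\pi_*$ is open. Therefore $\Aut(M)^{\circ} = \pi_*^{-1}(G^{\circ}) = \ker \psi$.
\end{proof}

The argument of \cite{EH90} needs a profinite group with a finite central subgroup that is a direct factor abstractly, but not topologically. To apply Theorem \ref{galois} we use such a group of class $2$ and exponent $4$. We must also check that the resulting central extension of $\Aut(M)$ has finite arity.

\begin{proof}[Proof of Theorem \ref{reconstruction}]
Let $\Gamma = \F_2^{\omega} \times \F_2^{\omega} \times \F_2^{\omega \times \omega}$, with the product topology and the multiplication
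\[
(x, y, z)(x', y', z') = (x + x',\ y + y',\ z + z' + x \otimes y').
\]
Here $x \otimes y'$ is the matrix $(x_i y'_j)_{i,j}$. This is a second countable profinite group of class $2$ and exponent $4$. Its center consists of the elements $(0,0,z)$. Every $(0, 0, x \otimes y)$ is a commutator, and the matrices $x \otimes y$ span a dense subspace. So the center of $\Gamma$ lies in the closure of its commutator subgroup.

Let $E$ be the identity matrix, let $F = \{(0,0,0), (0,0,E)\}$, and let $\Lambda = \Gamma/F$. Since $E$ has infinite rank, there is a linear functional $\theta$ on $\F_2^{\omega \times \omega}$ that vanishes on all matrices of finite rank and has $\theta(E) = 1$. Then $\theta(x,y,z) = \theta(z)$ defines an abstract homomorphism $\Gamma \to \F_2$ that is bijective on $F$.

Let $\Gamma_0 = \{(x,y,z) : x_0 = y_0 = z_{00} = 0\}$. This is an open normal subgroup with $\Gamma_0 \cap F = 1$. Put $\bar\Gamma = \Gamma/\Gamma_0$ and $\bar\Lambda = \Gamma/\Gamma_0 F$. Take $M, \psi, \nu$ from Theorem \ref{galois} for $\Lambda$ and $\bar\Lambda$, and write $\Sigma = \Aut(M)$. Define Polish groups
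\[
G_1 = \Sigma \times \F_2, \qquad G_2 = \{(\sigma, \gamma) \in \Sigma \times \Gamma : \psi(\sigma) = \gamma F\}.
\]
The map $(\sigma, \gamma) \mapsto (\sigma, \theta(\gamma))$ is an isomorphism of abstract groups $G_2 \to G_1$.

We show that $G_1$ and $G_2$ are not topologically isomorphic. We have $G_1/G_1^{\circ} \cong \Lambda \times \F_2$. The projection $G_2 \to \Gamma$ is onto with kernel $\Sigma^{\circ} \times 1$, so $G_2^{\circ} \leq \Sigma^{\circ} \times 1$. Conversely, let $O \leq G_2$ be open of finite index. The projection of $O \cap (\Sigma \times \Gamma_0)$ to $\Sigma$ is open of finite index, so contains $\Sigma^{\circ}$. Thus for each $\sigma \in \Sigma^{\circ}$ there is $\gamma \in \Gamma_0$ with $(\sigma, \gamma) \in O$. As $\psi(\sigma) = 1$, we get $\gamma \in \Gamma_0 \cap F = 1$. So $G_2^{\circ} = \Sigma^{\circ} \times 1$, and $G_2/G_2^{\circ} \cong \Gamma$. But $\Lambda \times \F_2$ has a central element outside the closure of its commutator subgroup, and $\Gamma$ does not.

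It remains to realize both groups as closed permutation groups of finite arity. For $G_1$, use the disjoint union of $M$ and a two-element set. For $G_2$, use the action on $M \sqcup \bar\Gamma$, with left multiplication on $\bar\Gamma$. Since $\Gamma_0 \cap F = 1$, an element of $\Lambda$ and an element of $\bar\Gamma$ with the same image in $\bar\Lambda$ have a unique common lift to $\Gamma$. So this action identifies $G_2$, as a topological group, with the closed group
\[
P = \{(\sigma, \delta) \in \Sigma \times \bar\Gamma : \psi(\sigma) \text{ and } \delta \text{ have the same image in } \bar\Lambda\}.
\]
Both projections of $P$ are onto.

Let $\Sigma$ be $k$-ary on $M$. We show that $P$ is $k$-ary. Consider tuples $(\bar a, \bar s)$ and $(\bar a', \bar s')$, with $\bar a, \bar a'$ from $M$ and $\bar s, \bar s'$ from $\bar\Gamma$, whose corresponding $k$-subtuples lie in the same $P$-orbits. There is $\sigma \in \Sigma$ with $\sigma \bar a = \bar a'$. By considering pairs, $s'_i s_i^{-1}$ does not depend on $i$, so there is $\delta \in \bar\Gamma$ with $\delta \bar s = \bar s'$. If $\bar a$ or $\bar s$ is empty, we are done by surjectivity of the projections. Otherwise, some element of $P$ sends $(a_1, s_1)$ to $(a'_1, s'_1)$, and its second coordinate must be $\delta$. Hence the image of $\delta$ in $\bar\Lambda$ is $\nu(a'_1)\nu(a_1)^{-1}$. This is also the image of $\psi(\sigma)$, so $(\sigma, \delta) \in P$, as required.

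So $G_1$ and $G_2$ are the automorphism groups of finitely homogeneous structures $M_1$ and $M_2$. By \cite{AZ86}, these structures are not bi-interpretable.
\end{proof}

\section{Open questions}

Conditions (P1) and (P2) concern sets of all sizes, so our construction does not describe the age of $M$ by finitely many forbidden substructures. A structure whose age has such a description is called \emph{finitely bounded}.

\begin{question}
Does every finitely bounded homogeneous structure have the small index property?
\end{question}

We have not tried to minimize the arity of the language, but the trees and the parameters both use relations of arity greater than two.

\begin{question}
Does every structure homogeneous in a finite binary relational language have the small index property? Is its Galois group finite?
\end{question}

Finally, every second countable profinite group is the Galois group of some $\omega$-categorical structure (\cite{EH90}). The bounds on class and exponent in Theorem \ref{galois} come from the finite fibers of the cover $N_0 \to Y^d$, and we do not know whether some such restriction is necessary.

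\begin{question}
Which profinite groups are Galois groups of finitely homogeneous structures? Must such a group have finite exponent?
\end{question}

\begin{thebibliography}{99}

\bibitem{AN98} S. A. Adeleke and P. M. Neumann, Relations related to betweenness: their structure and automorphisms, \emph{Mem. Amer. Math. Soc.} 131 (1998), no. 623.

\bibitem{AZ86} G. Ahlbrandt and M. Ziegler, Quasi finitely axiomatizable totally categorical theories, \emph{Ann. Pure Appl. Logic} 30 (1986), 63--82.

\bibitem{BM06} M. Bhattacharjee and D. Macpherson, Jordan groups and limits of betweenness relations, \emph{J. Group Theory} 9 (2006), 59--94.

\bibitem{BEKP18} M. Bodirsky, D. Evans, M. Kompatscher and M. Pinsker, A counterexample to the reconstruction of $\omega$-categorical structures from their endomorphism monoid, \emph{Israel J. Math.} 224 (2018), 57--82.

\bibitem{Cam87} P. J. Cameron, Some treelike objects, \emph{Quart. J. Math. Oxford} 38 (1987), 155--183.

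\bibitem{Cam26} P. J. Cameron, Around homogeneity, preprint, arXiv:2602.22181, 2026.

\bibitem{DNT86} J. D. Dixon, P. M. Neumann and S. Thomas, Subgroups of small index in infinite symmetric groups, \emph{Bull. London Math. Soc.} 18 (1986), 580--586.

\bibitem{EH90} D. M. Evans and P. R. Hewitt, Counterexamples to a conjecture on relative categoricity, \emph{Ann. Pure Appl. Logic} 46 (1990), 201--209.

\bibitem{EHN19} D. M. Evans, J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, Automorphism groups and Ramsey properties of sparse graphs, \emph{Proc. London Math. Soc.} 119 (2019), 515--546.

\bibitem{EMI97} D. M. Evans, D. Macpherson and A. A. Ivanov, Finite covers, in \emph{Model Theory of Groups and Automorphism Groups}, London Math. Soc. Lecture Note Ser. 244, Cambridge University Press, 1997.

\bibitem{Her98} B. Herwig, Extending partial isomorphisms for the small index property of many $\omega$-categorical structures, \emph{Israel J. Math.} 107 (1998), 93--123.

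\bibitem{HHLS93} W. Hodges, I. Hodkinson, D. Lascar and S. Shelah, The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph, \emph{J. London Math. Soc.} 48 (1993), 204--218.

\bibitem{KR07} A. S. Kechris and C. Rosendal, Turbulence, amalgamation, and generic automorphisms of homogeneous structures, \emph{Proc. London Math. Soc.} 94 (2007), 302--350.

\bibitem{Las91} D. Lascar, Autour de la propri\'et\'e du petit indice, \emph{Proc. London Math. Soc.} 62 (1991), 25--53.

\bibitem{Mac11} D. Macpherson, A survey of homogeneous structures, \emph{Discrete Math.} 311 (2011), 1599--1634.

\bibitem{Mut24} S. Mutchnik, An $\mathrm{NSOP}_1$ theory without the existence axiom, arXiv preprint, 2024.

\bibitem{Rub94} M. Rubin, On the reconstruction of $\aleph_0$-categorical structures from their automorphism groups, \emph{Proc. London Math. Soc.} 69 (1994), 225--249.

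\bibitem{SS20} D. Siniora and S. Solecki, Coherent extension of partial automorphisms, free amalgamation and automorphism groups, \emph{J. Symb. Log.} 85 (2020), 199--223.

\bibitem{Tru89} J. K. Truss, Infinite permutation groups II. Subgroups of small index, \emph{J. Algebra} 120 (1989), 494--515.

\bibitem{Zas39} H. Zassenhaus, Ein Verfahren, jeder endlichen $p$-Gruppe einen Lie-Ring mit der Charakteristik $p$ zuzuordnen, \emph{Abh. Math. Sem. Univ. Hamburg} 13 (1939), 200--207.

\end{thebibliography}

\end{document}
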